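\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\dm}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hf}{H_{\mathrm f}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\tE}{\widetilde E}
\newcommand{\cU}{\mathcal U}
\newcommand{\sy}{\mathsf y}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1} (#2).}
\newcommand{\proof}{\noindent\textbf{Proof}: }
\newcommand{\qed}{\hfill$\Box$\medskip}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
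\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\newtheorem{coro}[Thm]{Corollary}

\title{\textsf{Universal Bounds on the Retarded\\ van der Waals Potential}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider two neutral bodies of arbitrary non-relativistic quantum matter, minimally coupled to the quantized Maxwell field. Once the classical energy of the mean stray field is subtracted, the ground state energy is additive up to $C\hbar c\,a_1^3a_2^3R^{-7}$ for bodies of radii $a_1,a_2$ at distance $R$. For plates at distance $D$ it is additive up to $\pi^2\hbar c/45D^3$ per unit area, plus edge terms. The constants are absolute. They do not depend on the number of particles, their statistics, charges and masses, or the ultraviolet cutoff.
\end{abstract}

\section{Introduction}

In 1948 Casimir and Polder \cite{CP} found that the finite speed of light weakens the attraction of two distant atoms. London's $R^{-6}$ law is replaced by
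\begin{equation}\label{CP}
E(R)-E(\infty)\cong-\frac{23}{4\pi}\alpha_1\alpha_2R^{-7}\,,
\end{equation}
where $\alpha_1,\alpha_2$ are the static polarizabilities in Gaussian units and $\hbar=c=1$. In the same year Casimir \cite{Ca} obtained the energy
\begin{equation}\label{Cas}
-\frac{\pi^2}{720}\,D^{-3}
\end{equation}
per unit area for two ideal mirrors at distance $D$. Lifshitz \cite{Li} found the same power for dielectric plates, for which Coulomb forces alone would give $D^{-2}$. The exponents $7$ and $3$ are expected to be independent of what the bodies are made of \cite{FS}. Their derivations, however, rest on perturbation theory, on dispersion relations, or on replacing matter by a linear medium.

Without retardation the van der Waals law for atoms is a theorem \cite{MoS,LT,AS}. For non-relativistic QED much less is available. Miyao and Spohn \cite{MS1,MS2} obtain the $R^{-7}$ law, and the crossover to it, from the second cumulant of a functional integral. The higher cumulants are assumed to be negligible. They point out that at the crossover the interaction is of order $\alpha^8$ in the fine structure constant, far below the precision with which the energy of one atom is known. Rigorous results have been obtained within the dipole approximation: for harmonically bound electrons \cite{Mi}, at fourth order \cite{Ko}, and for an atom and a wall with at most one photon \cite{Ol}.

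For linear passive media there are bounds that do not depend on the material. The force between planar mirrors lies between Casimir's attraction and Boyer's repulsion \cite{Bo}, which is $7/8$ as strong; see \cite{LJR,HJ}, and \cite{VMCR} for a dipole near a body. Quantum energy inequalities bound the energy density in an empty region from below \cite{FP}. Reflection positivity fixes the sign of the force between conjugate mirror images \cite{KK,Ba}. None of these results bounds the interaction energy of bodies made of electrons and nuclei.

We prove such bounds for the full hamiltonian, with the exponents of (\ref{CP}) and (\ref{Cas}). There is one obvious obstruction. A body may carry permanent multipoles or magnetic domains, and the resulting classical forces can be arbitrarily strong. We therefore subtract the classical energy of the \emph{mean} field outside the bodies. Our main result is that nothing else has to be subtracted: the remaining interaction is bounded in terms of the geometry alone. No assumption is made on the coupling strength or the spectrum, and a ground state need not exist. For bodies of finite static polarizability we deduce that the interaction energy itself is $\mathcal O(R^{-7})$, so that the London term cancels exactly.

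In the proof each body sees the other as a random classical field, which is complex and time dependent. The effect of such a field is bounded by a static energy. This is a form of Gaussian domination \cite{FSS,DLS}, and since it is an operator norm bound it is insensitive to fermionic signs. For plates it is combined with an average in the spirit of the Berezin--Lieb inequalities \cite{Be,Lieb}, with the normal direction playing the role of time as in \cite{Ba}. The $R^{-7}$ bound needs a further cancellation, which we obtain from a Schwarz lemma for products of contractions.

Section 2 contains the model and the results. Gaussian domination is established in Section 3. The two bounds are proved in Sections 4 and 5, and Section 6 deals with the stray fields.

\section{Hamiltonians and main results}

We set $\hbar=c=1$ and use Heaviside units for charges. Let $\mathfrak F$ be the Fock space over $L^2(\R^3)\otimes\C^2$, with vacuum $\Omega$ and field energy $\Hf=\sum_\lambda\int\dm k\,|k|a(k,\lambda)^*a(k,\lambda)$. The transverse fields are
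\begin{equation}
\bA(y)=\sum_{\lambda=1,2}\int\frac{\dm k\;\varepsilon(k,\lambda)}{\sqrt{2|k|(2\pi)^3}}
\big(\ex^{\im k\cdot y}a(k,\lambda)+\ex^{-\im k\cdot y}a(k,\lambda)^*\big)\,,
\end{equation}
$\bB=\curl\bA$, and $\bE_\perp=-\im[\Hf,\bA]$. Smeared fields such as $\bB(g)=\int\bB\cdot g$ are complex linear in $g$. We write $g=g_\perp+g_\parallel$ for the Helmholtz decomposition. For real $p,m\in L^2$ one has the form bound
\begin{equation}\label{free}
\Hf-\bE_\perp(p)-\bB(m)+\tfrac12\|p\|^2+\tfrac12\|m\|^2\ge0\,.
\end{equation}
All charges are smeared by a real $\varphi\in C_c^\infty(\R^3)$ with $\int\varphi=1$. We set $\bA_\varphi(x)=\int\dm y\,\varphi(y-x)\bA(y)$, and similarly for $\bB$.

Let $\Lambda\subset\R^3$ be compact and convex. A \emph{body in $\Lambda$} consists of finitely many fixed charges and finitely many particles, of total charge zero. Particle $j$ has mass $M_j>0$, charge $q_j\in\R$, and spin $0$ or $\frac12$. It is confined to an open set $G_j$ by Dirichlet conditions. Identical particles may obey Bose or Fermi statistics. We require $x+\supp\varphi\subset\Lambda$ whenever $x$ lies in some $G_j$ or is the position of a fixed charge. The hamiltonian is
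\begin{equation}\label{H}
H=\sum_j\frac{\big(\sigma_j\cdot(-\im\nabla_j-q_j\bA_\varphi(x_j))\big)^2}{2M_j}+V
+\frac12\int\dm y\,\dm y'\,\frac{\rho(y)\rho(y')}{4\pi|y-y'|}+\Hf\,.
\end{equation}
Here $\rho$ is the smeared density of all charges, and the Pauli matrices are omitted for spin $0$. The optional potential $V$ is any bounded real function of the positions, symmetric in identical particles. In the representation in which $\bA$ is diagonal, the kinetic energy is a direct integral of non-negative closed forms. Also $\bA_\varphi$ is $\Hf^{1/2}$-bounded. Hence, for all values of the charges, (\ref{H}) is a closed form on the form domain $\mathcal Q$ of $-\Delta_{\mathrm{Dirichlet}}+\Hf$.

We consider two bodies in disjoint sets $\Lambda_1,\Lambda_2$, with hamiltonians $H_1,H_2$. The joint hamiltonian $H_{12}$ is (\ref{H}) for the charges of both bodies, with one photon field and $V=V_1+V_2$. We set $\Lambda_{12}=\Lambda_1\cup\Lambda_2$. The index $\nu\in\{1,2,12\}$ is dropped when a statement holds for all three systems. The ground state energy is $E=\inf\operatorname{spec}H$.

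The electric field is $\bE=\bE_\perp+\bE_\parallel$, where $\bE_\parallel$ is the Coulomb field of $\rho$. By (\ref{free}), the mean fields of a unit vector $\phi\in\mathcal Q$ are square integrable. We define the \emph{screened energy}
\begin{equation}\label{tE}
\tE=\inf_\phi\mathcal E(\phi)\,,\qquad
\mathcal E(\phi)=\la H\ra_\phi-\frac12\int_{\R^3\setminus\Lambda}\big(|\la\bE\ra_\phi|^2+|\la\bB\ra_\phi|^2\big)\,.
\end{equation}
Only squares of expectations are subtracted, so all field fluctuations are kept. Equivalently,
\begin{equation}\label{screen}
\begin{gathered}
\tE=\inf_{p,m}\,\inf\operatorname{spec}H(p,m)\,,\\
H(p,m)=H-\bE(p)-\bB(m)+\tfrac12\|p\|^2+\tfrac12\|m\|^2\,,
\end{gathered}
\end{equation}
where $p,m$ are real $L^2$ fields vanishing on $\Lambda$. They describe a static classical polarization and magnetization, adjusted to compensate the stray field. Our object of study is the screened interaction
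\begin{equation}
W=\tE_{12}-\tE_1-\tE_2\,.
\end{equation}
Throughout, $C$ denotes absolute constants.

\subsection{Distant bodies}

\begin{Thm}\label{balls}
Let $\Lambda_1,\Lambda_2$ be contained in balls of radii $a_1,a_2$ whose centers are at distance $R\ge4(a_1+a_2)$. Then, for any two bodies in $\Lambda_1,\Lambda_2$,
\begin{equation}
|W|\le C\,\frac{a_1^3a_2^3}{R^7}\,.
\end{equation}
\end{Thm}

For comparison, the formula of \cite{FS} gives $-(143/16\pi)a_1^3a_2^3R^{-7}$ for two ideally conducting spheres. For atoms of radius $\alpha^{-1}$ at distance $\alpha^{-\gamma}$ our bound is of order $\alpha^{7\gamma-6}$. This is the order predicted in \cite{MS2} for $\gamma\ge2$.

Retardation is essential here. If the photons are dropped from (\ref{H}), the substitution $M_j\to M_j/s$, $q_j\to\sqrt s\,q_j$, $V\to sV$ multiplies all energies by $s$ and leaves the geometry unchanged. So the London energy obeys no bound of this kind.

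\subsection{Plates}

\begin{Thm}\label{plates}
Let $\Sigma\subset\R^2$ be compact and convex, with area $|\Sigma|$ and perimeter $|\partial\Sigma|$. Let $\Lambda_1\subset\Sigma\times(-\infty,-D/2]$ and $\Lambda_2\subset\Sigma\times[D/2,\infty)$ with $D>0$. Then, for any two bodies in $\Lambda_1,\Lambda_2$,
\begin{equation}
-\mathcal C\le W\le\frac78\,\mathcal C\,,\qquad
\mathcal C=\frac{\pi^2}{45}\frac{|\Sigma|}{D^3}+\frac{\zeta(3)}{\pi^2}\frac{|\partial\Sigma|}{D^2}+\frac{\pi}{6D}\,.
\end{equation}
\end{Thm}

The plates may have any thickness. The two area terms are $16$ times the values of Casimir and of Boyer for ideal mirrors. We do not know whether this factor can be reduced to $1$.

\subsection{The unscreened energy}

Let $U=E-\tE\ge0$. The condition $U=0$ says that in every state the classical energy of the mean field outside $\Lambda$ is at most the excitation energy. Note that $U_1$ and $U_2$ each refer to a single body.

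\begin{coro}\label{true}
(i) In the setting of Theorem \ref{plates}, $E_{12}-E_1-E_2\ge-\mathcal C-U_1-U_2$.\smallskip\\
(ii) If $\Lambda_1,\Lambda_2$ are balls of radii $a_1,a_2$ and $R\ge8(a_1+a_2)$, then
\begin{equation}
|E_{12}-E_1-E_2|\le C\big(a_1^3a_2^3R^{-7}+U_1+U_2\big)\,.
\end{equation}
\end{coro}

The terms $U_\nu$ cannot be omitted, as two rigid dipoles show. They vanish in the following cases.

\begin{Prop}\label{inert}
(i) Consider a body in $\Lambda^0$. Suppose that in all static external fields $\mathbf e,\mathbf b$ without sources near $\Lambda^0$ its ground state energy is at least
\begin{equation}\label{pol}
E-\tfrac{2\pi}{3}r^3\sup_{\Lambda^0}\big(|\mathbf e|^2+|\mathbf b|^2\big)\,.
\end{equation}
Then $U=0$ for every $\Lambda$ containing the $r$-neighborhood of $\Lambda^0$.\smallskip\\
(ii) Suppose that a body has no fixed charges and consists of two groups of spinless particles, bosonic or distinguishable, which are copies of each other except for the sign of the charges. Let $V=v(x)+v(x')$, where $x,x'$ are the coordinates of the two groups. Then $U=0$. For two such bodies also $U_{12}=0$, and hence $W=E_{12}-E_1-E_2$.
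\end{Prop}

Thus $E_{12}-E_1-E_2=\mathcal O(R^{-7})$ whenever both bodies have finite polarizability in the sense of (\ref{pol}). We do not verify (\ref{pol}) for specific atoms with fixed nuclei. Nor do we determine the asymptotic coefficients, which depend on the material.

\section{Gaussian domination}

\subsection{The multipolar gauge}

We first make the coupling local by the Power--Zienau--Woolley transformation \cite{PZ,Wo}. For each body choose $x_0$ with $x_0+\supp\varphi\subset\Lambda$ and set
\[
P_x(y)=\sum_jq_j(x_j-x_0)\int_0^1\dm s\,\varphi\big(y-x_0-s(x_j-x_0)\big)\,.
\]
The sum includes the fixed charges. For the joint system the two polarizations are added. By convexity $\supp P_x\subset\Lambda$, and by neutrality $\operatorname{div}P_x=-\rho$. The unitary $\ex^{\im\bA(P_x)}$ preserves $\mathcal Q$. After conjugation with it,
\begin{equation}\label{PZW}
H=h(\bB)+\Hf-\bE_\perp(P_x)+\tfrac12\|P_x\|^2\,,\qquad\bE=\bE_\perp-P_x\,.
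\end{equation}
Here $h(\bB)$ consists of the first two terms of (\ref{H}), with $\bA_\varphi(x)$ replaced by
\[
\int_0^1\dm s\,s\,\bB_\varphi(x_0+s(x-x_0))\times(x-x_0)\,.
\]
So $h$ depends only on the magnetic field in $\Lambda$, and $h_{12}=h_1+h_2$. Adding a constant to $V$, we assume $h\ge0$. We use this representation unless stated otherwise.

Let $\mathbf d,\mathbf b\in L^2\cap\dot H^{-1/2}$ be real and divergence free. There is a Weyl operator which adds $\mathbf d$ to $\bE_\perp$ and $\mathbf b$ to $\bB$. We call it a displacement. It preserves $\mathcal Q$ and the quantity $\la\Hf\ra-\frac12\|\la\bE_\perp\ra\|^2-\frac12\|\la\bB\ra\|^2$. By (\ref{PZW}), \emph{a displacement which vanishes on $\Lambda$ leaves $\mathcal E$ invariant}.

\begin{lemm}\label{thin}
Let $\Lambda'$ be an open neighborhood of $\Lambda$. The infimum in (\ref{screen}) may be restricted to $p,m\in C_c^\infty(\Lambda'\setminus\Lambda)$.
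\end{lemm}
\proof The functional $\mathcal E$ is continuous in the form norm. The states with finitely many photons, all with momenta in a compact subset of $\R^3\setminus\{0\}$, are a form core. For such a state $\la\bE_\perp\ra=\curl\mathbf c$ and $\la\bB\ra=\curl\mathbf a$ with smooth $\mathbf c,\mathbf a\in L^2$. Take $\chi\in C_c^\infty(\Lambda')$ equal to $1$ near $\Lambda$, and displace by $\curl((\chi-1)\mathbf c)$ and $\curl((\chi-1)\mathbf a)$. Then $\mathcal E$ is unchanged and the mean fields are supported in $\Lambda'$. The optimal $p,m$ for the new state are their restrictions to $\Lambda'\setminus\Lambda$, which we approximate in $L^2$. \qed

\subsection{Time dependent sources}

For $s=(s^e,s^b)\in L^2(\R^3;\C^6)$ define the closed sectorial forms
\begin{align*}
H[s]&=H-\im\bE(s^e)-\bB(s^b)-\tfrac12s^e\cdot s^e\,,\\
\Hf[s]&=\Hf-\im\bE_\perp(s^e)-\bB(s^b)-\tfrac12s^e\cdot s^e\,.
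\end{align*}
A dot between $L^2$ fields denotes the \emph{bilinear} pairing. One has $H[s]=h+\Hf[s-(\im P_x,0)]$ and
\begin{equation}\label{real}
\Re H[s]=H(-\Im s^e,\Re s^b)-\tfrac12\|\Re s\|^2\,.
\end{equation}

Fix $\beta>0$. Let $S(\tau)$ be a step function on a bounded interval $I$, vanishing on $[0,\beta]\times\Lambda$. Let $\cU_I(S)$ be the ordered product of semigroups, later times to the left, with generator $H[S(\tau)]$ for $\tau\in[0,\beta]$ and $\Hf[S(\tau)]$ otherwise. By (\ref{real}), (\ref{screen}) and (\ref{free}),
\begin{equation}\label{norm}
\|\cU_I(S)\|\le\exp\Big(-\tE\,|I\cap[0,\beta]|+\tfrac12\|\Re S\|^2_{L^2(I\times\R^3)}\Big)\,.
\end{equation}
The map $\cU_I$ is entire on each finite dimensional space of step functions \cite[Chs.~VII, IX]{K1}. By (\ref{norm}) and Cauchy's estimate it is Lipschitz on $L^2$-bounded sets. It therefore extends to an entire function of $S\in L^2$ vanishing on $[0,\beta]\times\Lambda$, and (\ref{norm}) persists.

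We regard $S=(S^e,S^b)$ as a two-form on $\R^4$, with $S^e_j=S_{0j}$ and $S^b=(S_{23},S_{31},S_{12})$. Let $\vartheta$ be complex conjugation combined with the pull-back under a time reflection, $(\vartheta S)(\tau)=(-\overline{S^e},\overline{S^b})(\tau_0-\tau)$. It turns each generator into its adjoint.

Let $\Pi=\dm(-\Delta)^{-1}\dm^*$ be the orthogonal projection onto the closed two-forms in $L^2(\R^4)$. Then $1-\Pi$ projects onto the co-closed forms. The Hodge star is an isometric involution which exchanges the two subspaces. The Euclidean Maxwell field is the centered Gaussian process $F(S)$ with covariance $S\cdot\Pi S'$. A random variable is \emph{localized in $O$} if it is measurable with respect to the $F(S)$ with $S$ supported in $O$.

\begin{lemm}\label{FK}
Let $f$ be a unit vector in the particle space. There are random variables $\Psi^n_f$, localized in $[0,\beta]\times\Lambda$ and with $|\Psi_f^n|\le1$, such that
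\begin{equation}
\la f\otimes\Omega,\cU_I(S)f\otimes\Omega\ra=\lim_{n\to\infty}\EE\big(\Psi_f^n\,\ex^{F(S)}\big)
\end{equation}
for all bounded $I\supset[0,\beta]$ and all $S\in L^2(I\times\R^3)$ vanishing on $[0,\beta]\times\Lambda$. For the joint system $\Psi^n_{f_1\otimes f_2}=\Psi^n_{f_1}\Psi^n_{f_2}$.
\end{lemm}
\proof Consider first the free field, and a step function $S$ with values in $C_c^\infty$. Insert operators $\ex^{\im\bB(g_j)}$, $g_j\in C_c^\infty$ real, at times $\tau_j$ into the propagator generated by $\Hf[S(\tau)]$. The vacuum expectation equals
\[
\EE\exp\Big(F(S)+\im\sum_jF^b_{\tau_j}(g_j)\Big)\,,
\]
where $F^b_\tau$ is the magnetic part of $F$ at time $\tau$. Indeed, by Wick's theorem it suffices to compare covariances. The time ordered covariance of $\bA(\tau)=\ex^{\tau\Hf}\bA\ex^{-\tau\Hf}$ is $Q_\perp/(k_0^2+k^2)$, with $Q_\perp$ the transverse projection, and $\partial_\tau\bA=\im\bE_\perp$. So the time ordered covariance of $(\im\bE_\perp,\bB)$ agrees with $\Pi$ except in the $ee$ block. There it is $-k^2Q_\perp/(k_0^2+k^2)=\Pi^{ee}-1$, and the term $\frac12s^e\cdot s^e$ supplies the missing $1$.

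By linearity and bounded approximation, the identity extends to insertions which are bounded functions of $\bB$ with values in the operators on the particle space. Approximating $x\mapsto P_x$ by simple functions, it also extends to the source $S-(\im P_x,0)$.

The Trotter product formula holds for the form sum of two closed sectorial forms with a common dense domain \cite[with Addendum]{K2}. We apply it to $h+\Hf[s-(\im P_x,0)]$ with time step $\delta=2^{-n}\beta$. This proves the claim for $S$ with jumps at dyadic multiples of $\beta$, with the time ordered product
\begin{equation}\label{Psi}
\Psi^n_f=\Big\la f,\prod_{j=1}^{2^n}\Big(\ex^{-\delta h(F^b_{j\delta})}\,
\ex^{-\im F(1_{[(j-1)\delta,j\delta]}\otimes(P_x,0))}\Big)f\Big\ra\,.
\end{equation}
All factors are contractions, and for the joint system they are tensor products. General $S$ follow by density, since $|\Psi_f^n|\le1$. \qed

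\subsection{Partition functions in a complex field}

Choose disjoint bounded open neighborhoods $\Lambda_1',\Lambda_2'$ of $\Lambda_1,\Lambda_2$. Set $O_\nu=(-1,\beta+1)\times\Lambda_\nu'$ and $O_{12}=O_1\cup O_2$. \emph{Data} for the body $\nu=1,2$ consist of
\begin{itemize}
\item a unit vector $f_\nu$ in the particle space,
\item real fields $p_\nu,m_\nu\in C_c^\infty(\Lambda_\nu'\setminus\Lambda_\nu)$,
\item a purely imaginary source $Y_\nu\in L^2((-1,0)\times\Lambda_\nu)$.
\end{itemize}
We extend $Y_\nu$ by $(-\im p_\nu,m_\nu)$ on $[0,\beta]$, and to $(\beta,\beta+1)$ by the reflection $\vartheta$ about $\beta/2$. For the joint system we take $f_{12}=f_1\otimes f_2$ and $Y_{12}=Y_1+Y_2$. For a complex closed form $w\in L^2$ define
\begin{equation}\label{Z}
Z(w)=\lim_n\EE\big(\Theta^n\,\ex^{F(w)-w\cdot w/2}\big)\,,\qquad
\Theta^n=\Psi_f^n\,\ex^{F(Y)-\|\Re Y\|^2/2}\,.
\end{equation}
The limit is taken along a subsequence on which all three sequences $\Psi^n$ converge weakly in $L^2$. The $\Theta^n$ are localized in $O$ and bounded in every $L^r$, $r<\infty$. Moreover $\Theta^n_{12}=\Theta_1^n\Theta_2^n$.

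By Lemma \ref{FK}, $Z(0)=\la\Phi,\ex^{-\beta H(p,m)}\Phi\ra$ with $\Phi=\cU_{(-1,0)}(Y)f\otimes\Omega$. These vectors are total, by the Reeh--Schlieder argument. In detail, the photon part of $\Phi$ is a non-zero multiple of the exponential vector of
\[
\int_{-1}^0\dm\tau\,\ex^{\tau\Hf}\big(\im\bE_\perp(Y^e(\tau))+\bB(Y^b(\tau))\big)\Omega\,.
\]
By analyticity it suffices that these one-photon states are dense for complex $Y$. If $g$ is orthogonal to all of them, then $\la g,\ex^{\tau\Hf}\bB(y)\Omega\ra$ vanishes on an open set. This function is real analytic for $\tau<0$, so $g=0$. With Lemma \ref{thin} and the spectral theorem we conclude that
\begin{equation}\label{rate}
\sup_{\text{data}}\ \lim_{\beta\to\infty}\beta^{-1}\log Z_\nu(0)=-\tE_\nu\,.
\end{equation}

\begin{Prop}\label{GD}
$Z(w)$ depends only on the restriction of $w$ to $O$. If $w'\in L^2$ is co-closed and agrees with $w$ on $O$, then
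\begin{equation}
|Z(w)|\le\exp\big(-\beta\tE+\tfrac12\|\Im w\|^2+\tfrac12\|\Re w'\|^2\big)\,.
\end{equation}
\end{Prop}
\proof For real $S$ and closed $w$,
\begin{equation}\label{expo}
\EE\big(\ex^{\im F(S)}\ex^{F(w)-w\cdot w/2}\big)=\ex^{-S\cdot\Pi S/2+\im S\cdot w}\,.
\end{equation}
The $\ex^{\im F(S)}$ with $S$ supported in $O$ are total among the $L^r$ variables localized in $O$. This proves the first claim.

For the second, put $S=w-w'$. Then $F(S)=F(w)$, and $S$ vanishes on $O$. Since $w$ and $w'$ lie in orthogonal subspaces,
\[
\|\Re(Y+S)\|^2=\|\Re Y\|^2+\|\Re w\|^2+\|\Re w'\|^2\,.
\]
Apply Lemma \ref{FK} and (\ref{norm}) to $Y+S$, after truncating $S$ in time, and remove the truncation. Finally use $\Re(w\cdot w)=\|\Re w\|^2-\|\Im w\|^2$. \qed

The next lemma says that the interaction can be switched on or off by averaging over complex classical fields.

\begin{lemm}\label{switch}
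Let $t\in\C$. Let $(w_1,w_2)$ and $w$ be centered Gaussian random variables with values in the complex closed forms in $L^2$. Suppose that for $S_\nu$ supported in $O_\nu$, $\nu=1,2$,
\begin{gather*}
\EE(S_\nu\cdot w_\nu)^2=0\,,\qquad\EE(S_1\cdot w_1)(S_2\cdot w_2)=t\,S_1\cdot\Pi S_2\,,\\
\EE(S_\nu\cdot w)^2=0\,,\qquad\EE(S_1\cdot w)(S_2\cdot w)=(t-1)\,S_1\cdot\Pi S_2\,.
\end{gather*}
Suppose also that $\exp\frac12(\|\Im w_1\|^2+\|\Im w_2\|^2)$ and $\exp\frac12\|\Im w\|^2$ are integrable. Then
\begin{equation}
\EE\,Z_1(w_1)Z_2(w_2)=\EE\,Z_{12}(w)\,.
\end{equation}
\end{lemm}
\proof Replace $\Theta_1^n,\Theta^n_2$ in (\ref{Z}) by arbitrary $\Theta_\nu\in L^{2r}$ localized in $O_\nu$, and $\Theta_{12}^n$ by their product. By H\"older's inequality,
\[
\big|\EE\big(\Theta\,\ex^{F(w)-w\cdot w/2}\big)\big|\le\|\Theta\|_r
\exp\Big(\frac{\|\Re w\|^2}{2(r-1)}+\frac12\|\Im w\|^2\Big)\,.
\]
The integrability assumption means that the trace class covariances of the imaginary parts have norm less than $1$. So for large $r$ these bounds are integrable, and both sides are bounded bilinear forms in $(\Theta_1,\Theta_2)$. For $\Theta_\nu=\ex^{\im F(S_\nu)}$, (\ref{expo}) shows that both sides equal
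\[
\exp\big(-\tfrac12S_1\cdot\Pi S_1-\tfrac12S_2\cdot\Pi S_2-t\,S_1\cdot\Pi S_2\big)\,.
\]
By density they agree for $\Theta_\nu=\Theta_\nu^n$. Let $n\to\infty$ by dominated convergence. \qed

\section{The $D^{-3}$ bound}

We prove Theorem \ref{plates}. Since $\mathcal C$ is continuous in $\Sigma$ and $D$, we may assume that the neighborhoods $\Lambda_\nu'$ also satisfy the geometric hypothesis.

\step{1}{Evanescent waves} We write points of $\R^4$ as $(\sy,y_3)$ with $\sy=(\tau,y_1,y_2)$. Let $\mathfrak h$ be the real Hilbert space of divergence free fields $v\in L^2(\R^3_{\sy};\R^3)$, with orthonormal basis $v_n$. On $\mathfrak h$ let $\kappa=\sqrt{-\Delta}$ and $J=\kappa^{-1}\curl$. The operator $J$ is an orthogonal involution. Regarding $v$ as a one-form, set
\begin{equation}
u^\pm v=\dm\big((2\kappa)^{-1/2}\ex^{\pm\kappa y_3}v\big)\qquad\text{for }\pm y_3<0\,.
\end{equation}
The Hodge star exchanges the normal derivative of the potential with its curl. So, for a suitable orientation,
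\begin{equation}\label{dual}
*\,u^\pm v=\pm u^\pm Jv\,.
\end{equation}
For $S_\nu$ supported in $O_\nu$ we claim that
\begin{equation}\label{modes}
S_1\cdot\Pi S_2=\sum_n(S_1\cdot u^+v_n)(S_2\cdot u^-v_n)\,.
\end{equation}
To see this, put $j_1(k)=\int\ex^{\im k\cdot\sy+|k|y_3}\dm^*S_1$ and $j_2(k)=\int\ex^{-\im k\cdot\sy-|k|y_3}\dm^*S_2$. The left side equals $(2\pi)^{-3}\int\dm k\,(2|k|)^{-1}j_1(k)\cdot j_2(k)$. Since $\dm^*\dm^*=0$, the normal component of $j_\nu$ is $-\im$ times its component along $k$. These two components therefore cancel in $j_1\cdot j_2$. The two transverse components give the right side.

\step{2}{Closed extensions} Let $L_1v$ be the closed $L^2$ form of least norm which equals $u^+v$ on $O_1$. Define $L_2v$ likewise with $u^-v$ on $O_2$, and $L_{12}v$ with both conditions. Each $L_\nu$ is linear. To estimate them we use the profiles
\[
g_1=\ex^{-\kappa D/2-\kappa|y_3+D/2|}\,,\qquad g_2=\ex^{-\kappa D/2-\kappa|y_3-D/2|}\,,
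\]
and $g_{12}$, which is $\ex^{-\kappa|y_3|}$ for $|y_3|\ge D/2$ and the matching multiple of $\cosh\kappa y_3$ in between. The numbers $c_\nu(\kappa)=(2\kappa)^{-1}\int\dm y_3\,(g_\nu'^2+\kappa^2g_\nu^2)$ are
\[
c_1=c_2=\ex^{-\kappa D}\,,\qquad c_{12}=2(\ex^{\kappa D}+1)^{-1}\,.
\]
The trial extension $\dm((2\kappa)^{-1/2}g_\nu v)$ shows that
\begin{equation}\label{op}
L_\nu^*L_\nu\le c_\nu(\kappa)\,.
\end{equation}

A second trial extension is obtained by cutting off each plane wave,
\[
\int\frac{\dm k}{\sqrt{2\kappa(2\pi)^3}}\;\dm\big(\chi_\kappa(\sy)g_\nu(y_3)\ex^{\im k\cdot\sy}\hat v(k)\big)\,,\qquad\kappa=|k|\,.
\]
Here $\chi_\kappa=\exp(-\mu\operatorname{dist}(\sy,[-1,\beta+1]\times\Sigma))$ with $\mu=\max(\kappa,1/\beta)$. The exterior derivative of a one-form is bounded in $L^2$ by its gradient. Computing the Hilbert--Schmidt norm, we find for every function $\gamma\ge0$
\begin{equation}\label{tr}
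\Tr\big(\gamma(\kappa)^{1/2}L_\nu^*L_\nu\gamma(\kappa)^{1/2}\big)
\le\frac1{\pi^2}\int_0^\infty\dm\kappa\,\kappa^2\gamma(\kappa)c_\nu(\kappa)\mathcal V(\kappa)\,,
\end{equation}
where $\mathcal V(\kappa)=\int\dm\sy\,(\chi_\kappa^2+\kappa^{-2}|\nabla\chi_\kappa|^2)$. By Steiner's formula the level set at distance $r$ has area $\beta(|\partial\Sigma|+2\pi r)+\mathcal O(1+r^2)$. Hence, for $\beta\ge1$,
\begin{equation}\label{vol}
\mathcal V(\kappa)=\beta\Big(|\Sigma|+\frac{|\partial\Sigma|}\kappa+\frac\pi{\kappa^2}\Big)+\mathcal O(1+\kappa^{-3})\qquad\text{if }\kappa\ge1/\beta\,,
\end{equation}
and $\mathcal V(\kappa)=\mathcal O(\beta\kappa^{-2})$ if $\kappa<1/\beta$. In particular $L_\nu$ is Hilbert--Schmidt.

We also need some Hilbert--Schmidt map $L'$ such that $L'v$ is closed, equals $u^+v$ on $O_1$, and equals $-u^-v$ on $O_2$. It is obtained by multiplying the potentials $\pm(2\kappa)^{-1/2}\ex^{\pm\kappa y_3}v$ with fixed smooth cutoffs of compact support in $\{\pm y_3<0\}$.

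\step{3}{Switching the interaction on and off} Let $\xi=\sum\xi_nv_n$ and $\xi'=\sum\xi_n'v_n$, with independent centered real Gaussian coefficients of variance $\frac12$. Hilbert--Schmidt operators map them to Gaussian variables in $L^2$. Set
\[
Q=\tfrac12(L_1^*L_1+L_2^*L_2)\,,\qquad Q'=\tfrac12L_{12}^*L_{12}\,.
\]
Both are trace class, and by (\ref{op}) their eigenvalues are less than $1$. Thus $\EE\,\ex^{\la\xi,Q\xi\ra}=\det(1-Q)^{-1/2}$, and likewise for $Q'$.

By (\ref{modes}), Lemma \ref{switch} applies with $t=1$, $w=0$, and
\[
w_1=L_1(\xi+\im\xi')\,,\qquad w_2=L_2(\xi-\im\xi')\,.
\]
By (\ref{dual}), the co-closed forms $*L_1J(\xi+\im\xi')$ and $-{*}L_2J(\xi-\im\xi')$ agree with $w_1$ on $O_1$ and with $w_2$ on $O_2$. Proposition \ref{GD} gives
\begin{equation}\label{on}
Z_{12}(0)\le\ex^{-\beta(\tE_1+\tE_2)}\,\EE\,\ex^{\la J\xi,QJ\xi\ra+\la\xi',Q\xi'\ra}
=\frac{\ex^{-\beta(\tE_1+\tE_2)}}{\det(1-Q)}\,.
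\end{equation}

Next take $t=0$, $w_1=w_2=0$, and $w=L'\xi+\im L_{12}\xi'$. This form equals $u^+(\xi+\im\xi')$ on $O_1$ and $-u^-(\xi-\im\xi')$ on $O_2$, so Lemma \ref{switch} applies again. The co-closed form $*L_{12}J\xi+\im\,{*}L'J\xi'$ agrees with $w$ on $O_{12}$. Therefore
\begin{equation}\label{off}
Z_1(0)Z_2(0)\le\frac{\ex^{-\beta\tE_{12}}}{\det(1-Q')}\,.
\end{equation}

\step{4}{The determinants} The function $\ell(s)=-s^{-1}\log(1-s)$ is increasing and convex on $[0,1)$. By (\ref{op}), $Q\le q(\kappa)=\ex^{-\kappa D}$. If $Qv=sv$ with $\|v\|=1$, then by Jensen's inequality
\[
\ell(s)\le\ell(\la v,qv\ra)\le\la v,\ell(q)v\ra\,.
\]
Multiply by $s$, sum over the eigenvectors, and use (\ref{tr}) with $\gamma=\ell(q)$. This gives
\[
-\log\det(1-Q)\le-\frac1{\pi^2}\int_0^\infty\dm\kappa\,\kappa^2\log(1-\ex^{-\kappa D})\,\mathcal V(\kappa)
=\beta\,\mathcal C+o(\beta)\,.
\]
Here we used (\ref{vol}) and $-\int_0^\infty\dm\kappa\,\kappa^n\log(1-\ex^{-\kappa D})=n!\,\zeta(n+2)D^{-n-1}$.

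For $Q'$ we have $q=(\ex^{\kappa D}+1)^{-1}$, so $-\log(1-q)=\log(1+\ex^{-\kappa D})$. The three terms of $\mathcal C$ are then multiplied by $\frac78,\frac34,\frac12$. The determinants do not depend on the data. Inserting the estimates into (\ref{on}), (\ref{off}) and using (\ref{rate}), we obtain $-\mathcal C\le W\le\frac78\mathcal C$. \qed

\section{The $R^{-7}$ bound}

For distant bodies the exchange of one photon has relative strength $\epsilon=(a_1a_2)^{3/2}R^{-3}$. A direct use of Proposition \ref{GD}, as in Section 4, gives $|W|\le C\epsilon/R$, whereas we need $C\epsilon^2/R$. To gain the second power we cut time into blocks of length $R$ and use that the propagators of the blocks are contractions. We first isolate this argument.

\subsection{Products of contractions}

\begin{lemm}\label{schwarz}
Let $\Gamma$ be an entire operator valued function on $\C$ with $\|\Gamma(s)\|\le\ex^{|s|^2}$. Let $B$ be a contraction and $B'$ a bounded operator on a second Hilbert space. Then
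\begin{multline*}
\big|\la(\Gamma(0)\otimes B)\phi,(\Gamma'(0)\otimes B')\phi\ra\big|\\
\le C\|B'\|\,\|\phi\|\big(\|\phi\|^2-\|(\Gamma(0)\otimes B)\phi\|^2\big)^{1/2}\,.
\end{multline*}
\end{lemm}
\proof By Cauchy's estimates, $\|\Gamma(0)+s\Gamma'(0)\|^2\le1+C|s|^2$ for all $s$. Put $T=\Gamma(0)^*\Gamma'(0)$ and $N_r=1-\Gamma(0)^*\Gamma(0)+Cr^2$. Then $2\Re(sT)\le N_r$ for $|s|=r$. So $N_r^{-1/2}TN_r^{-1/2}$ has numerical radius at most $1/2r$, and hence norm at most $1/r$. It follows that
\[
|\la\phi,(T\otimes B^*B')\phi\ra|\le r^{-1}\|B'\|\la\phi,(N_r\otimes1)\phi\ra\,.
\]
Now use $\|(\Gamma(0)\otimes1)\phi\|\ge\|(\Gamma(0)\otimes B)\phi\|$ and optimize in $r$. \qed

Let $X^\nu=\bigoplus_{j=1}^NX_j^\nu$, $\nu=1,2$, be complex separable Hilbert spaces. We write $z\in X^1\oplus X^2$ as $(z_j)$ with $z_j\in X_j^1\oplus X_j^2$. Let $\Gamma_j(z_j)$ be entire functions with values in the bounded operators on a Hilbert space, such that
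\begin{equation}\label{growth}
\|\Gamma_j(z_j)\|\le\ex^{\|z_j\|^2}\,.
\end{equation}
For an interval of integers $I=[m,n]$ with $|I|$ elements, put $\Gamma_I(z)=\Gamma_n(z_n)\cdots\Gamma_m(z_m)$.

Let $K\in X^1\otimes X^2$ have the Schmidt decomposition $\sum s_ke_k\otimes e_k'$, with $\|K\|_1=\sum s_k<\infty$ and $\|K\|=\max s_k$. With independent standard complex Gaussians $g_k$ set
\[
z_K=(u_1,u_2)=\Big(\sum\sqrt{s_k}\,g_ke_k,\ \sum\sqrt{s_k}\,\bar g_ke_k'\Big)\,.
\]
Then $\EE\,u_\nu\otimes u_\nu=0$ and $\EE\,u_1\otimes u_2=K$. Moreover,
\begin{equation}\label{gauss}
\EE\,\ex^{c\|z_K\|^2}=\prod_k(1-2cs_k)^{-1}\le\ex^{4c\|K\|_1}\qquad\text{if }0\le4c\|K\|\le1\,.
\end{equation}
For $\|K\|\le\frac18$ define $G_I(K,z)=\EE\,\Gamma_I(z+z_K)$. By (\ref{growth}) and (\ref{gauss}),
\begin{equation}\label{crude}
\|G_I(K,z)\|\le\exp\big(2\|z\|^2+8\|K\|_1\big)\,.
\end{equation}
The function $s\mapsto\EE\,\Gamma_I(z+sz_K)$ is holomorphic for $|s|^2<2$. Wick's rule for its Taylor coefficients gives
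\begin{equation}\label{wick}
G_I(K,z)=\sum_{n\ge0}\frac1{n!}\,\partial_K^n\Gamma_I(z)\,,\qquad\partial_K=\sum_ks_k\,\partial_{e_k}\partial_{e_k'}\,.
\end{equation}
Since $\partial_K$ is linear in $K$, the function $G_I$ is holomorphic in $(K,z)$. The same computation for a sum of two independent Gaussians shows that
\begin{equation}\label{semi}
G_I(K+K',0)=\EE\,G_I(K,z_{K'})\qquad\text{if }\|K\|+\|K'\|\le\tfrac18\,.
\end{equation}

Let $K_{ij}\in X_i^1\otimes X_j^2$ be the blocks of $K$. For $I=[m,n]$ put $K_I=K_{mn}+K_{nm}$ if $m<n$, and $K_I=K_{nn}$ if $m=n$. Finally set
\[
T_I=\partial_{K_I}\Gamma_I(0)\,,\qquad\Delta_I(\phi)=\big(\|\phi\|^2-\|\Gamma_I(0)\phi\|^2\big)^{1/2}\,.
\]
Note that $\Delta_I$ is a seminorm, bounded by the norm.

\begin{lemm}\label{chain}
There is an absolute $\lambda_0>0$ with the following property. Let $0<\lambda\le\lambda_0$ and $N\ge5$. Suppose that $\|K_{ij}\|_1\le\lambda(1+|i-j|)^{-4}$ for all $i,j$, and that
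\begin{equation}\label{hyp}
\Re\la\Gamma_I(0)\phi,T_I\phi\ra\le\lambda|I|^{-4}\|\phi\|\,\Delta_I(\phi)
\end{equation}
for all $\phi$ and all $I\subset[3,N-2]$. Then $\|G_{[1,N]}(K,0)\|\le\exp C(1+\lambda^2N)$.
\end{lemm}
\proof Let $M=\lfloor c/\lambda\rfloor$. The constant $c$ is chosen such that $\sum_{i,j\in J}\|K_{ij}\|_1\le\frac1{16}$ for every interval $J$ with $|J|\le M$. We write $K^J=\sum_{i,j\in J}K_{ij}$. In Steps 1 and 2 we show that, for such $J\subset[3,N-2]$ and $z$ supported in $J$,
\begin{equation}\label{short}
\|G_J(K^J,z)\|\le\exp C\big(\lambda^2|J|+\|z\|^2\big)\,.
\end{equation}
For $\|z\|\ge1$ this follows from (\ref{crude}). So let $\|z\|\le1$, and renumber $J$ to start at $1$.

\step{1}{A recursion} Let $\pi_n=(K^{[1,n]},(z_1,\dots,z_n,0,\dots))$ and $\pi_0=0$. For a unit vector $\phi_0$ set $\phi_n=G_{[1,n]}(\pi_n)\phi_0$. Put $\eta_n=\lambda+\|z_n\|$ and $\eta_I=\sum_{j\in I}\eta_j$.

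By (\ref{crude}) and Cauchy's estimates, $G_{[1,n]}$ and its first two derivatives are bounded by absolute constants on the convex set $\{\|K\|_1\le\frac1{16},\|z\|\le1\}$. In particular $\|\phi_n\|\le C$. The increment $\pi_n-\pi_{n-1}$ consists of $z_n$ and $\sum_{m\le n}K_{[m,n]}$, and has norm $\mathcal O(\eta_n)$.

Expand $G_{[1,n]}$ to first order at $\pi_{n-1}$. The value there, applied to $\phi_0$, is $\Gamma_n(0)\phi_{n-1}$. In the derivative along $K_I$, $I=[m,n]$, move the base point from $\pi_{n-1}$ to $\pi_{m-1}$. This costs $\mathcal O(\lambda|I|^{-4}\eta_I)$. At $\pi_{m-1}$ the average factorizes, and the derivative is $T_IG_{[1,m-1]}(\pi_{m-1})$. Hence
\begin{multline}\label{rec}
\phi_n=\Gamma_n(0)\phi_{n-1}+\partial_{z_n}\Gamma_n(0)\phi_{n-1}\\
+\sum_{I=[m,n]}\Big(T_I\phi_{m-1}+\mathcal O(\lambda|I|^{-4}\eta_I)\Big)+\mathcal O(\eta_n^2)\,,
\end{multline}
where the sum runs over $1\le m\le n$. The bound on the first derivative also gives $\phi_n=\Gamma_n(0)\phi_{n-1}+\mathcal O(\eta_n)$. Since the $\Gamma_j(0)$ are contractions,
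\begin{equation}\label{drift}
\phi_j=\Gamma_{[m,j]}(0)\phi_{m-1}+\mathcal O(\eta_{[m,j]})\,.
\end{equation}

\step{2}{Loss against gain} Let $\delta_n=\Delta_{\{n\}}(\phi_{n-1})$ and $\delta_I=\sum_{j\in I}\delta_j$. Then
\[
\|\phi_n\|^2=\|\phi_{n-1}\|^2-\delta_n^2
+2\Re\la\Gamma_n(0)\phi_{n-1},\phi_n-\Gamma_n(0)\phi_{n-1}\ra+\mathcal O(\eta_n^2)\,.
\]
We insert (\ref{rec}). By Lemma \ref{schwarz} with $B=B'=1$, the term with $\partial_{z_n}$ contributes at most $C\eta_n\delta_n$. For $I=[m,n]$, telescoping and (\ref{drift}) give
\[
\Delta_I(\phi_{m-1})\le\sum_{j\in I}\Delta_{\{j\}}\big(\Gamma_{[m,j-1]}(0)\phi_{m-1}\big)\le\delta_I+C|I|\eta_I\,.
\]
Also $\Gamma_n(0)\phi_{n-1}=\Gamma_I(0)\phi_{m-1}+\mathcal O(\eta_I)$ and $\|T_I\|\le C\lambda|I|^{-4}$. By (\ref{hyp}), the term indexed by $I$ contributes at most $C\lambda|I|^{-4}(\delta_I+|I|\eta_I)$.

Now sum over $n$. Each $j$ lies in at most $l$ intervals of length $l$, and $\sum l^{-2}<\infty$. Since $\lambda\le\eta_j$, we obtain
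\[
\|\phi_{|J|}\|^2\le1+\sum_j\big(-\delta_j^2+C\eta_j\delta_j+C\eta_j^2\big)\le1+C\sum_j\eta_j^2\,.
\]
This proves (\ref{short}).

\step{3}{Long products} Split $[1,N]$ into $\{1,2\}$, $\{N-1,N\}$, and at most $N/M+1$ intervals of length at most $M$. Write $K=K'+K''$, where $K'=\sum_JK^J$ is summed over these pieces. By Schur's test $\|K'\|,\|K''\|\le C\lambda$. Each cut contributes at most $C\lambda$ to $\|K''\|_1$, so $\|K''\|_1\le C(1+\lambda^2N)$.

The operator $G_{[1,N]}(K',z)$ is the ordered product of the $G_J(K^J,z)$. We use (\ref{crude}) for the two end pieces and (\ref{short}) for the others. This bounds its norm by $\exp C(1+\lambda^2N+\|z\|^2)$. The lemma follows from (\ref{semi}) and (\ref{gauss}). \qed

\subsection{Proof of Theorem \ref{balls}}

We take $R$ as the unit of length, so that $\epsilon=(a_1a_2)^{3/2}$. Theorem \ref{plates}, with $D=\frac12$ and a disc of radius $\frac14$, gives $|W|\le C$. We may therefore assume that $\epsilon$ is smaller than a suitable absolute constant.

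Let $\Lambda'_\nu$ and $\mathcal B_\nu$ be the concentric open balls of radii $2a_\nu$ and $3a_\nu$. Let $\beta$ be a positive integer, $N=\beta+4$, and $\mathcal I_j=(j-3,j-2)$ for $1\le j\le N$.

\step{1}{Extensions which are local in time} Let $X_j^\nu$ be the space of two-forms on $\mathcal I_j\times\mathcal B_\nu$ with the norm
\[
\|u\|^2=C_1\sum_{|n|\le2}a_\nu^{2|n|}\int_{\mathcal I_j\times\mathcal B_\nu}|\partial_y^nu|^2\,.
\]
With $y$ measured from the center of the ball, define a one-form $\theta[u]$ with time and space components
\[
-\int_0^1\dm s\;y\cdot u^e(\tau,sy)\qquad\text{and}\qquad\int_0^1\dm s\;s\,u^b(\tau,sy)\times y\,.
\]
By the Poincar\'e lemma, $\dm\theta[u]=u$ if $\dm u=0$. Choose a smooth real cutoff $\chi_\nu$ which is $1$ on $O_\nu$, has compact support in $(-2,\beta+2)\times\mathcal B_\nu$, is independent of $\tau$ on $[0,\beta]$, and satisfies $|\chi_\nu|\le1$, $|\nabla\chi_\nu|\le C/a_\nu$. Set
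\[
w_\nu(u)=\chi_\nu u+\dm\chi_\nu\wedge\theta[u]\,,\qquad w_\nu'(u)=*\,w_\nu(*u)\,.
\]
Both maps act at fixed time, and both forms equal $u$ on $O_\nu$. By Sobolev's inequality we can fix the absolute constant $C_1$ such that their $L^2$ norms are at most $\frac12\|u\|$.

Call $u\in X^\nu$ a \emph{solution} if it is closed and co-closed in $(-2,\beta+2)\times\mathcal B_\nu$. In this case $w_\nu(u)=\dm(\chi_\nu\theta[u])$ is closed and $w_\nu'(u)$ is co-closed on all of $\R^4$. For the joint system put $w_{12}(u_1,u_2)=w_1(u_1)+w_2(u_2)$, and likewise for $w_{12}'$.

\step{2}{The blocks} For each of the three systems, and $u$ supported in the time interval $\mathcal I_j$, define
\begin{multline*}
\Gamma_j^\nu(u)=\exp\Big(\tE_\nu|\mathcal I_j\cap[0,\beta]|-\tfrac12\|\Re Y_\nu\|_{L^2(\mathcal I_j\times\R^3)}^2-\tfrac12w_\nu(u)\cdot w_\nu(u)\Big)\\
\times\cU_{\mathcal I_j}\big(Y_\nu+w_\nu(u)-w_\nu'(u)\big)\,.
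\end{multline*}
These functions are entire. Since $w_\nu-w_\nu'$ vanishes on $O_\nu$, (\ref{norm}) gives $\|\Gamma_j^\nu(u)\|\le\ex^{\|u\|^2}$. For solutions, Lemma \ref{FK} yields
\begin{equation}\label{blocks}
\ex^{\beta\tE_\nu}Z_\nu(w_\nu(u))=\la f_\nu\otimes\Omega,\Gamma^\nu_{[1,N]}(u)f_\nu\otimes\Omega\ra\,.
\end{equation}
We thus have two families satisfying (\ref{growth}): the product family $\Gamma_j^1(u_1)\otimes\Gamma^2_j(u_2)$ and the joint family $\Gamma_j^{12}(u_1,u_2)$. We denote their Gaussian averages over $[1,N]$ by $G^\otimes$ and $G^{12}$.

\step{3}{The photon propagator} Off the diagonal, the kernel of $\Pi$ is a smooth function of the difference of its arguments, homogeneous of degree $-4$. There it coincides with the kernel of $\Pi-1$, so it is closed and co-closed in each variable. Let $K\in X^1\otimes X^2$ be its restriction. We claim that
\begin{equation}\label{decay}
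\|K_{ij}\|_1\le C\epsilon\,(1+|i-j|)^{-4}\,.
\end{equation}
To see this, rescale both balls to unit size. The norm of $X_j^\nu$ becomes $a_\nu^{3/2}$ times a fixed norm. The balls of radii $\frac72a_\nu$ are at distance at least $\frac18$. So on a fixed neighborhood of the rescaled blocks, the derivatives of the kernel of order $n$ are bounded by $C_n(1+|i-j|)^{-4}$. A smooth cutoff and a Fourier series give (\ref{decay}).

The Schmidt vectors of $K$ are solutions. Hence $z_{tK}=(u_1,u_2)$ is almost surely a pair of solutions. For $|t|\le3$ we can therefore apply Lemma \ref{switch} to $(w_1(u_1),w_2(u_2))$ and $w_{12}(z_{(t-1)K})$. The integrability follows from (\ref{gauss}), since $\|K\|\le C\epsilon$. Together with (\ref{blocks}) this gives
\begin{equation}\label{Xi}
\Xi(t):=\big\la G^\otimes(tK,0)\big\ra=\ex^{-\beta W}\big\la G^{12}((t-1)K,0)\big\ra\,.
\end{equation}
The expectations are taken in the unit vectors $(f_1\otimes\Omega)\otimes(f_2\otimes\Omega)$ and $f_{12}\otimes\Omega$. By (\ref{wick}), $\Xi$ is holomorphic near $\{|t|\le3\}$. Its values at $0$ and $1$ are
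\begin{equation}\label{ends}
\Xi(0)=\ex^{\beta(\tE_1+\tE_2)}Z_1(0)Z_2(0)\,,\qquad\Xi(1)=\ex^{\beta(\tE_1+\tE_2)}Z_{12}(0)\,.
\end{equation}

\step{4}{Attraction} For the product family, $T_I$ is a sum of terms $s_k\,\partial_{e_k}\Gamma_I^1(0)\otimes\partial_{e'_k}\Gamma_I^2(0)$. We apply Lemma \ref{schwarz} to each of them, with $\Gamma(s)=\Gamma^1_I(se_k)$ and $B=\Gamma_I^2(0)$. By (\ref{decay}), the tensor $tK$ then satisfies the hypotheses of Lemma \ref{chain} with $\lambda=C\epsilon$. Thus
\begin{equation}\label{disc}
\log|\Xi(t)|\le C(1+\epsilon^2N)\qquad\text{for }|t|\le3\,.
\end{equation}
Take $t=1$ and let $\beta\to\infty$. By (\ref{ends}) and (\ref{rate}), $W\ge-C\epsilon^2$.

\step{5}{Repulsion} Consider the joint family and an interval $I\subset[3,N-2]$, which corresponds to times in $[0,\beta]$. The operator
\[
\Gamma_I^{12}(0)=\ex^{-|I|(H_{12}(p,m)-\tE_{12})}
\]
lies between $0$ and $1$. Hence $\|(1-\Gamma_I^{12}(0))\phi\|\le\Delta_I(\phi)$.

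Let $\vartheta$ be the reflection about the midpoint of this time interval. There it fixes $Y_{12}$ and commutes with $w_{12}$ and $w_{12}'$. So $\Gamma_I^{12}(z)^*=\Gamma_I^{12}(\vartheta z)$. Since $\Pi$ is real and reflection invariant, $K_I$ is invariant under $\vartheta\otimes\vartheta$. It follows that $T_I=\partial_{K_I}\Gamma_I^{12}(0)$ is self-adjoint. For real $s$ with $|s|\le2$ we conclude that
\[
\Re\la\Gamma_I^{12}(0)\phi,\im sT_I\phi\ra=\Re\la(\Gamma_I^{12}(0)-1)\phi,\im sT_I\phi\ra
\le C\epsilon|I|^{-4}\|\phi\|\Delta_I(\phi)\,.
\]
So Lemma \ref{chain} applies to the joint family with the tensor $\im sK$. By (\ref{Xi}),
\begin{equation}\label{line}
\log|\Xi(1+\im s)|\le-\beta W+C(1+\epsilon^2N)\qquad\text{for }-2\le s\le2\,.
\end{equation}

The function $\log|\Xi|$ is subharmonic in the half disc $\{|t-1|<2,\ \Re t<1\}$. Let $\omega_0>0$ be the harmonic measure of its diameter, seen from $t=0$. By (\ref{disc}) and (\ref{line}),
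\[
\log\Xi(0)\le-\omega_0\beta W+C(1+\epsilon^2N)\,.
\]
By (\ref{ends}) and (\ref{rate}), the supremum of $\lim\beta^{-1}\log\Xi(0)$ over the data is $0$. Hence $W\le C\epsilon^2$. Restoring the unit of length gives $|W|\le Ca_1^3a_2^3R^{-7}$. \qed

\section{Stray fields}

\noindent\textbf{Proof of Corollary \ref{true}}: Since $E_{12}\ge\tE_{12}$, we have $E_{12}-E_1-E_2\ge W-U_1-U_2$. This proves (i) and the lower bound in (ii).

For the upper bound, let a prime denote the quantities in (\ref{tE}) for the balls of doubled radii. Then $\tE_\nu\le\tE'_\nu\le E_\nu$. By Theorem \ref{balls}, both $\tE_{12}$ and $\tE'_{12}$ differ from $E_1+E_2$ by at most
\[
\delta=U_1+U_2+Ca_1^3a_2^3R^{-7}\,.
\]
Choose $\phi$ in the core of Lemma \ref{thin} with $\mathcal E'(\phi)\le\tE'_{12}+\delta$. Its mean field energy in the two shells $a_\nu<|y|<2a_\nu$ equals $\mathcal E'(\phi)-\mathcal E(\phi)$, which is at most $3\delta$.

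The fields $\la\bE_\perp\ra$ and $\la\bB\ra$ are divergence free. So their normal components on $|y|=2a_\nu$ have mean zero, and are bounded in $H^{-1/2}$ by the $L^2$ norms in the shell. Solve the Neumann problem in $2a_\nu<|y|<3a_\nu$ with these data on the inner sphere and zero data on the outer one. This continues the mean fields from the doubled balls to divergence free fields which vanish outside the tripled balls. Their energy outside the doubled balls is at most $C\delta$, with an absolute constant by scaling.

Displace $\phi$ so that it has these mean fields. This does not change $\mathcal E'$. Hence $E_{12}\le\mathcal E'(\phi)+C\delta\le E_1+E_2+C\delta$. \qed

\noindent\textbf{Proof of Proposition \ref{inert}}: (i) We use the Coulomb gauge (\ref{H}). Let $p,m\in C_c^\infty(\R^3\setminus\Lambda)$. The displacement by $(p_\perp,m_\perp)$ turns $H(p,m)$ into the hamiltonian of the body in the external fields $\mathbf e=-p_\parallel$, $\mathbf b=m_\perp$, plus the constant $\frac12\|p_\parallel\|^2+\frac12\|m_\parallel\|^2$. In $\Lambda$ we have $\mathbf e=p_\perp$ and $\mathbf b=-m_\parallel$. So both fields are free of curl and divergence there, and thus harmonic. By the mean value inequality,
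\[
\tfrac{4\pi}3r^3\sup_{\Lambda^0}\big(|\mathbf e|^2+|\mathbf b|^2\big)\le\|p_\parallel\|^2+\|m_\parallel\|^2\,.
\]
With (\ref{pol}) this gives $H(p,m)\ge E$, that is, $U=0$.

(ii) We combine the diamagnetic inequality with the positivity due to charge symmetry, which goes back to \cite{FrP}. Let $\Psi_g^n$ denote (\ref{Psi}) for the first group alone. Then $\Psi^n_{g\otimes\bar g'}=\Psi^n_g\overline{\Psi^n_{g'}}$. The vectors $f=g\otimes\bar g'$ are total, so they suffice in (\ref{rate}).

By the Feynman--Kac--It\^o formula, $\Psi_f^n$ is the integral over paths of $\overline{f(x_\beta)}f(x_0)\ex^{\im\mathcal A}$ against a positive measure, where $\mathcal A$ is real and linear in $F$. The Gaussian average of $\ex^{\im\mathcal A+\im F(\Im Y)}$ is positive. Inserting the factor $\ex^{F(\Re Y)}$ multiplies its modulus by at most $\ex^{\|\Re Y\|^2/2}$. Therefore
\[
|\EE\,\Theta^n|\le\EE\big(\Psi^n_{|f|}\,\ex^{\im F(\Im Y)}\big)\le\EE\,|\Psi^n_{|g|}|\,|\Psi^n_{|g'|}|
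\le\big(\EE\,\Psi^n_{|g|\otimes|g|}\;\EE\,\Psi^n_{|g'|\otimes|g'|}\big)^{1/2}\,.
\]
By Lemma \ref{FK} the limit of the right side is at most $\ex^{-\beta E}$. So $Z(0)\le\ex^{-\beta E}$, and (\ref{rate}) gives $\tE\ge E$. The same proof applies to the joint system, with the first groups of the two bodies taken together. \qed

\end{document}
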